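\documentclass[reqno]{amsart}

\usepackage{amssymb, amsfonts}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\dv}{div}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}
\title[A uniform curvature bound]{A uniform curvature bound for hyper-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
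The curvature of a compact hyper-K\"ahler manifold of unit volume is shown to be at most $r^{-2}$ outside a set of volume $Cr^4$, where $C$ depends only on the dimension. Nothing is assumed about the topology or the diameter. In complex dimension $2n\ge4$, a bound on the scale invariant integral $\int|R|^{2n}$ alone leaves finitely many deformation types. Both results come from a monotonicity formula that survives collapsing.
\end{abstract}

\maketitle

\section{Introduction}
Does each dimension contain only finitely many deformation types of compact hyper-K\"ahler manifolds? Kim and Laza \cite{kl20} approached this question through the second Betti number, which they bounded assuming a conjecture on the cohomology. Much more is now known when $b_2\ge5$. The SYZ theorem \cite{em26,oai26} and the results of \cite{efgms} give finiteness in that range, Fu--Wang--Zheng \cite{fwz1,fwz2} have found explicit bounds on $b_2$, and a classification has been announced (see \cite{emar}). All of this work starts from a nonzero isotropic class in $H^2(X,\ZZ)$. Such a class need not exist if $b_2=4$, and cannot exist if $b_2=3$. In view of Cheeger's finiteness theorem \cite{che70}, one may try instead to bound the geometry of the Ricci-flat metric. Here we prove estimates of this kind that hold for every value of $b_2$.

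One such estimate is already available. Let $X$ be a compact hyper-K\"ahler manifold of complex dimension $2n$, with a hyper-K\"ahler metric of volume $1$ and curvature tensor $R$. Hitchin and Sawon \cite{hs01} showed that $(\int_X|R|^2)^n$ is a universal positive multiple of $\int_X\td^{1/2}$. This is a positive rational number with denominator bounded in terms of $n$, and it is at most $1$ by Jiang \cite{jia23}. Therefore
\begin{equation}\label{eq:hs}
c\le\int_X|R|^2\le C .
\end{equation}
Throughout, $c$ and $C$ denote positive constants that depend only on $n$ and may change from line to line.

For $n\ge2$ the exponent in \eqref{eq:hs} is below the critical exponent $2n$, and $X$ may be arbitrarily collapsed. We show that \eqref{eq:hs} nevertheless controls the curvature pointwise on most of $X$. The \emph{curvature radius} at a point $x$ is
\[ \rho(x)=\sup\{r>0:\ |R|\le r^{-2}\text{ on }B(x,r)\}. \]

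\begin{maintheorem}
Let $X$ be a compact hyper-K\"ahler manifold of complex dimension $2n$, with a hyper-K\"ahler metric of volume $1$.
\begin{enumerate}
\item For every $r>0$,
\[ \vol\{x\in X:\ \rho(x)<r\}\le Cr^4 . \]
\item Assume $n\ge2$ and put $\cE=\int_X|R|^{2n}$. Then
\[ \diam X\le e^{C\cE},\qquad \sup_X|R|\le\exp\big(e^{C\cE}\big). \]
In particular, for any $E$, only finitely many deformation types of dimension $2n$ admit a hyper-K\"ahler metric with $\cE\le E$.
\end{enumerate}
\end{maintheorem}

Behind both parts is a regularity theorem for balls. Write $V(x,r)=\vol B(x,r)$ and
\[ \Theta(x,r)=\frac{r^4}{V(x,r)}\int_{B(x,r)}|R|^2 . \]

\begin{theorem}\label{thm:reg}
There is $\varepsilon=\varepsilon(n)>0$ with the following property. On any complete hyper-K\"ahler manifold of complex dimension $2n$, if $\Theta(x,r)\le\varepsilon$, then
\[ \sup_{B(x,r/4)}|R|^2\le Cr^{-4}\,\Theta(x,r). \]
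In particular, the manifold is flat if $\liminf_{r\to\infty}\Theta(x,r)<\varepsilon$.
\end{theorem}

\begin{remark}
For general Ricci-flat metrics, the classical statement of this type uses $|R|^{2n}$ in place of $|R|^2$. Thus the case $n=1$ of Theorem \ref{thm:reg} is due to Anderson \cite{and92}, and Cheeger--Tian \cite{ct06} proved a stronger result in that dimension. In higher dimensions, the $L^2$ theory of Cheeger--Tian \cite{ct05}, Cheeger--Naber \cite{cn15} and Jiang--Naber \cite{jn21} assumes that the metric is not collapsed. It gives part (1) with a constant depending on $\diam X$. Similarly, the finiteness theorem of Anderson--Cheeger \cite{ac91} needs a bound on the diameter as well as on $\cE$. Curvature bounds for collapsing metrics are known along particular degenerations (e.g., \cite{gtz13,li22}). As far as we know, the uniform estimate (1) is new even for manifolds of $\mathrm{K3}^{[2]}$ type.
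\end{remark}

\begin{remark}
Theorem \ref{thm:reg} is false for Calabi--Yau manifolds: Calabi's metric on the canonical bundle of $\PP^2$ is not flat and has $\Theta(x,r)=O(r^{-2})$. The estimates in (2) are false for K3 surfaces, where $\cE$ is constant. Kummer surfaces near their orbifold limit show that the exponent $4$ in (1) cannot be increased.
\end{remark}

\begin{remark}
We do not bound $\cE$, so we do not settle the finiteness question for $b_2\le4$. By (2), that question is equivalent to a bound, in terms of $n$, for the infimum of $\cE$ over each deformation type. Part (1) is unconditional, and it describes most of $X$ when the diameter is large. Indeed, by \eqref{eq:thin} below, the injectivity radius on $\{\rho\ge r\}$ tends to zero as $\diam X\to\infty$. So outside a set of volume $Cr^4$, the manifold collapses with bounded curvature, in the sense of \cite{cfg92}.
\end{remark}

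The proof rests on an analogy. On a K\"ahler manifold with nonnegative bisectional curvature, Cao--Ni \cite{cn05} proved a version of Hamilton's matrix Harnack inequality \cite{ham93a}, and Ni \cite{ni04} obtained a monotonicity formula that is insensitive to volume growth (compare also \cite{ham93b}). Our metrics have no such positivity. However, the average of their sectional curvatures over a quaternionic line vanishes, and this suffices for a Harnack inequality for the quaternionic part of the Hessian. That is exactly the part seen by the stress tensor of $R$. We deduce that
\[ t\longmapsto t^2e^{t\Delta}|R|^2 \]
is nondecreasing, which leads to Theorem \ref{thm:reg} and to (1). For (2), we attach to $R$ a nonnegative determinant whose integral is bounded below by \eqref{eq:hs}. It is small on most of $X$ if the diameter is large. On the other hand, an adaptation of M\"uller's higher integrability of determinants \cite{mul90} shows that it cannot concentrate while $\cE$ stays bounded.

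\section{Curvature of hyper-K\"ahler manifolds}\label{sec:background}
This section collects the identities and the standard estimates that we need. Let $(X,g)$ be a complete Riemannian manifold of real dimension $4n$ with parallel orthogonal complex structures $I$, $J$ and $K=IJ$. Types of forms refer to $I$, and $\sigma=\omega_J+i\omega_K$ is the holomorphic symplectic form. As usual, a \emph{compact hyper-K\"ahler manifold} is also required to be simply connected with $H^{2,0}(X)=\CC\sigma$. The metric is Ricci-flat, and $R(Lv,Lw)=R(v,w)$ for $L=I,J,K$. Our sign convention is that $R(w,v,v,w)$ is the sectional curvature for orthonormal $v,w$.

For a symmetric $2$-tensor $A$, put
\[ \overline A(v,w)=\frac14\sum_{L\in\{1,I,J,K\}}A(Lv,Lw). \]
The map $A\mapsto\overline A$ is a parallel orthogonal projection which preserves nonnegativity. Let $\mathring R A$ be the symmetric tensor with $\mathring RA(w,w)=\sum_{a,b} R(w,e_a,e_b,w)A_{ab}$ in an orthonormal frame $(e_a)$. Finally, set
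\[ f=|R|^2,\qquad Q_{ij}=\sum_{k,l,m}R_{iklm}R_{jklm}. \]
Then $Q\ge0$, $\overline Q=Q$ and $\tr Q=f$. The next two identities are well known; for the first, see e.g.\ \cite{klz08}.

\begin{lemma}\label{lem:identities}
\begin{enumerate}
\item $\overline{\mathring RA}=0$ for every symmetric $2$-tensor $A$.
\item $4\dv Q=df$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first item we may take $A=v\otimes v$. The first Bianchi identity gives
\[ R(w,v,v,w)+R(Iw,v,v,Iw)=R(v,Iv,Iw,w). \]
Replacing $w$ by $Jw$ changes the sign of the right side, because $IJ=-JI$ and $R$ is $J$-invariant in its last two arguments. Adding the two equations proves the claim.

For the second item, recall that $\nabla_iR_{iklm}=0$ on a Ricci-flat manifold (repeated indices are summed). By the second Bianchi identity,
\[ \nabla_iQ_{ij}=\tfrac12R_{iklm}(\nabla_iR_{jklm}-\nabla_kR_{jilm})=\tfrac12R_{iklm}\nabla_jR_{iklm}=\tfrac14\nabla_jf. \qedhere \]
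\end{proof}

Following the usual correspondence in quaternionic pluripotential theory \cite{av06}, we associate to $Q$ the $2$-form
\[ \Omega(v,w)=Q(Jv,w)+iQ(Kv,w). \]
Each tangent space is an orthogonal sum of $n$ quaternionic lines on which $Q$ acts by scalars $q_1,\dots,q_n\ge0$. If $\sigma=\sum\sigma_j$ is the corresponding decomposition, then $\Omega=\sum q_j\sigma_j$. So $\Omega$ has type $(2,0)$, and
\[ \Omega^n=(\det Q)\,\sigma^n,\qquad\text{where}\quad \det Q:=q_1\cdots q_n\ge0 . \]

\begin{lemma}\label{lem:closed}
We have $\partial\Omega=0$ and $4\,d^*\Omega=df\circ J+i\,df\circ K$.
\end{lemma}
\begin{proof}
Let $\Lambda_J=\frac12\sum_a\iota_{Je_a}\iota_{e_a}$, and define $\Lambda_K$ in the same way. A real $2$-form $\eta$ that is invariant under $I,J,K$ has $\Lambda_J\eta=0$, and hence
\[ \Lambda_J(\eta\wedge\eta)(v,w)=-\sum_a(\iota_{e_a}\eta\wedge\iota_{Je_a}\eta)(v,w)=-2\langle\iota_{Jv}\eta,\iota_w\eta\rangle . \]
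The same holds for $K$. Apply this to the forms $\eta_{lm}=R(\cdot,\cdot,e_l,e_m)$. We get
\[ \Omega=-\tfrac12(\Lambda_J+i\Lambda_K)P,\qquad P=\sum_{l,m}\eta_{lm}\wedge\eta_{lm}. \]
The Pontryagin form $P$ is closed of type $(2,2)$, so $\partial P=0$. The operator $\Lambda_J+i\Lambda_K$ is contraction with a parallel bivector of type $(0,2)$. Such a bivector is antiholomorphic, so the operator commutes with $\partial$. Thus $\partial\Omega=0$. The formula for $d^*\Omega$ follows from $\Omega(v,w)=-Q(v,Jw)-iQ(v,Kw)$ and Lemma \ref{lem:identities}(2).
\end{proof}

\begin{corollary}\label{cor:mass}
If $X$ is a compact hyper-K\"ahler manifold of volume $1$, then
\[ \int_X\det Q=\Big(\frac1{4n}\int_Xf\Big)^n\ge c. \]
\end{corollary}
\begin{proof}
By the Hodge decomposition, $\Omega=a\sigma+\partial\beta$ for a constant $a$ and a $(1,0)$-form $\beta$. Taking the inner product with $\sigma$ gives $a=\frac1{4n}\int_Xf$. By Stokes' theorem, $\int_X\Omega^n\wedge\bar\sigma^n=a^n\int_X\sigma^n\wedge\bar\sigma^n$. The lower bound is \eqref{eq:hs}.
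\end{proof}

We end with three consequences of $\mathrm{Ric}\ge0$. None of them requires a lower bound on volume. Our Laplacian is $\Delta=\tr\nabla^2$, its heat kernel is $H_t(x,y)$, and $u_t=e^{t\Delta}u$.

First, $V(x,r)/r^{4n}$ is nonincreasing in $r$ by Bishop--Gromov. Hence the maximal function
\[ Mu(x)=\sup_{r>0}\frac1{V(x,r)}\int_{B(x,r)}|u| \]
satisfies the weak $L^1$ inequality, and the strong $L^n$ inequality if $n\ge2$, with constants depending only on $n$.

Second, with $d=d(x,y)$, the estimates of Li--Yau \cite{ly86} and Hamilton--Kotschwar \cite{kot07} read
\begin{equation}\label{eq:heat}
\frac{c\,e^{-d^2/3t}}{V(x,\sqrt t)}\le H_t(x,y)\le\frac{C\,e^{-d^2/5t}}{V(x,\sqrt t)},\qquad |\nabla\log H_t|\le\frac C{\sqrt t}\Big(1+\frac d{\sqrt t}\Big).
\end{equation}
They imply $|\nabla H_t|\le Ct^{-1/2}H_{2t}$. For a function $u\ge0$ we therefore have
\begin{equation}\label{eq:heat2}
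|\nabla u_t|\le Ct^{-1/2}u_{2t},\qquad\text{and}\qquad u_t(y)\le C\,Mu(z)\ \text{ if }\ d(y,z)\le6\sqrt t .
\end{equation}

Third, the mean value inequality holds (see \cite{sc92}): if $u\ge0$ and $\Delta u\ge-Cs^{-2}u$ on $B(y,s)$, then
\begin{equation}\label{eq:mean}
u(y)\le\frac{C}{V(y,s)}\int_{B(y,s)}u .
\end{equation}

\section{Proof of Main Theorem}
Everything in this section follows from the next statement, which is proved in Section \ref{sec:mono}.

\begin{theorem}\label{thm:mono}
Let $X$ be a complete hyper-K\"ahler manifold and $x\in X$.
\begin{enumerate}
\item $\Theta(x,s)\le C\,\Theta(x,r)$ whenever $0<s\le r$.
\item If $X$ is compact, then $t^2f_t(x)$ is a nondecreasing function of $t$.
\end{enumerate}
\end{theorem}

Once smallness of $\Theta$ passes to smaller balls, regularity is a standard point-picking argument.

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Let $y$ maximize $\big(\frac r2-d(x,y)\big)^2|R|(y)$ on the closed ball of radius $r/2$ about $x$. We may assume that the maximum is positive. Put
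\[ k=|R|(y),\qquad 2a=\tfrac r2-d(x,y),\qquad s=\min\{a,k^{-1/2}\}. \]
Then $|R|\le4k$ on $B(y,a)$. A Ricci-flat metric satisfies $\Delta f\ge-C|R|f$, so $\Delta f\ge-Cs^{-2}f$ on $B(y,s)$. By \eqref{eq:mean}, Theorem \ref{thm:mono}(1) and volume comparison,
\[ k^2s^4\le C\,\Theta(y,s)\le C\,\Theta(y,r/2)\le C_1\Theta(x,r) \]
for some $C_1=C_1(n)$. Choose $\varepsilon<1/C_1$. Then $k^2s^4<1$, which forces $s=a$. For $z\in B(x,r/4)$, the choice of $y$ now gives
\[ (r/4)^4|R|^2(z)\le(2a)^4k^2\le16C_1\Theta(x,r). \]
The last assertion of the theorem follows by letting $r\to\infty$.
\end{proof}

For the rest of this section, $X$ is a compact hyper-K\"ahler manifold of volume $1$. We write $D=\diam X$ and $F=Mf$. Note that $F\ge f$, that $D\ge c$ by Bishop's inequality, and that $\rho$ is $1$-Lipschitz.

\begin{corollary}\label{cor:radius}
$\rho^{-4}\le CF$ on $X$.
\end{corollary}
\begin{proof}
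Given $x$, define $r$ by $r^4F(x)=\varepsilon$. Then $\Theta(x,r)\le\varepsilon$, and Theorem \ref{thm:reg} gives $\rho(x)\ge cr$.
\end{proof}

To bound the diameter, we estimate the integral in Corollary \ref{cor:mass} separately on $\{F>\lambda\}$ and on $\{F\le\lambda\}$.

\begin{proposition}\label{prop:high}
Assume $n\ge2$. There is $\lambda_0=\lambda_0(n)\ge1$ such that for all $\lambda>\lambda_0$,
\[ \int_{\{F>\lambda\}}\det Q\le\frac{C\,\cE}{\log(\lambda/\lambda_0)} . \]
\end{proposition}
\begin{proof}
Let $\Omega_t$ be the solution of the Hodge heat equation with initial value $\Omega$. It is a $\partial$-closed $(2,0)$-form. On a Ricci-flat K\"ahler manifold, the Hodge Laplacian agrees with the rough Laplacian on $(2,0)$-forms and on $1$-forms. Kato's inequality therefore gives $|\Omega_t|\le Cf_t$. Moreover, the heat flow commutes with $d$, with $d^*$, and with the action of $J$ and $K$ on $1$-forms. So Lemma \ref{lem:closed} gives $|d^*\Omega_t|\le C|\nabla f_t|$. Since $\frac{d}{dt}\Omega_t=-2\partial d^*\Omega_t$, we obtain from \eqref{eq:heat2}
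\begin{equation}\label{eq:beta}
\Omega-\Omega_t=\partial\beta_t,\qquad \beta_t=2\int_0^td^*\Omega_s\,ds,\qquad|\beta_t|\le C\int_0^ts^{-1/2}f_{2s}\,ds .
\end{equation}

By \eqref{eq:hs} and the weak $L^1$ inequality, there is $\lambda_0\ge1$ such that the open set $U=\{F>\lambda\}$ is not all of $X$ for $\lambda\ge\lambda_0$. By the Vitali lemma, $U$ is covered by balls $B_j=B(x_j,r_j)$ with $r_j=\frac14\dist(x_j,X\setminus U)$ such that the balls $\frac15B_j$ are disjoint. The doubled balls $2B_j$ lie in $U$. Those containing a given point have comparable radii, so there are at most $C$ of them.

Fix $j$ and put $t=r_j^2$. Every point of $2B_j$ is within $6r_j$ of a point where $F\le\lambda$. By \eqref{eq:heat2}, both $f_t$ and $f_{2t}$ are at most $C\lambda$ on $2B_j$. For $s\le t$, Theorem \ref{thm:mono}(2) and \eqref{eq:heat2} then give
\[ f_{2s}\le C\min\{F,\ (t/s)^2\lambda\}\le C\,(t/s)^{1/4}\lambda^{1/8}F^{7/8}\qquad\text{on }2B_j. \]
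Substituting in \eqref{eq:beta}, we find $|\beta_t|\le Cr_j\lambda^{1/8}F^{7/8}$ on $2B_j$.

Next, write $\Omega^n-\Omega_t^n=\partial\beta_t\wedge\Psi$, where $\Psi=\sum_{k=0}^{n-1}\Omega^k\wedge\Omega_t^{n-1-k}$ is $\partial$-closed and $|\Psi|\le CF^{n-1}$. Let $0\le\chi\le1$ be a cutoff function equal to $1$ on $B_j$, supported in $2B_j$, with $|\nabla\chi|\le C/r_j$. The form $\chi\beta_t\wedge\Psi\wedge\bar\sigma^n$ has type $(2n-1,2n)$, so Stokes' theorem yields
\[ \int_X\chi\,\Omega^n\wedge\bar\sigma^n=\int_X\chi\,\Omega_t^n\wedge\bar\sigma^n-\int_X\partial\chi\wedge\beta_t\wedge\Psi\wedge\bar\sigma^n . \]
As $\det Q\ge0$, and $F>\lambda$ on $2B_j$, it follows that
\[ \int_{B_j}\det Q\le C\int_{2B_j}\big(\lambda^n+\lambda^{1/8}F^{n-1/8}\big)\le C\lambda^{1/8}\int_{2B_j}F^{n-1/8}. \]
Summing over $j$, we arrive at
\[ m(\lambda):=\int_{\{F>\lambda\}}\det Q\le C\lambda^{1/8}\int_{\{F>\lambda\}}F^{n-1/8}. \]
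Integrate this against $d\lambda/\lambda$ and use the strong $L^n$ inequality, which is where $n\ge2$ enters:
\[ \int_{\lambda_0}^\infty m(\lambda)\,\frac{d\lambda}\lambda\le C\int_XF^n\le C\int_Xf^n=C\,\cE . \]
Since $m$ is nonincreasing, the proposition follows.
\end{proof}

On the complementary set, we use the fact that a long manifold carries an almost parallel vector field.

\begin{lemma}\label{lem:field}
There is a smooth vector field $v$ on $X$ with $|v|\le1$ and
\[ \int_X\big(1-|v|^2\big)+\int_X|\nabla v|^2\le CD^{-1/2}. \]
\end{lemma}
\begin{proof}
Fix $p\in X$ and choose $p'$ with $a=d(p,p')\ge D/2$. For $r<a$, the ball $B(p,r)$ lies in $B(p',a+r)\setminus B(p',a-r)$. By Bishop--Gromov, this annulus has volume at most $1-\big(\frac{a-r}{a+r}\big)^{4n}$. Hence
\begin{equation}\label{eq:thin}
V(p,r)\le Cr/D\qquad\text{for all }r>0 .
\end{equation}
Let $h=\sqrt{1+d(p,\cdot)^2}$ and $\delta=D^{-1/2}$. Taking $r=D^{1/2}$ in \eqref{eq:thin} shows that $\int_Xh^{-1}\le C\delta$. We have $|\nabla h|^2=1-h^{-2}$ almost everywhere, and $\Delta h\le4n/h$ as distributions by Laplacian comparison. Thus $\Delta h$ is a measure of total mass zero, whose total variation is at most $C\delta$.

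Put $e(t)=\int_X|\nabla h_t|^2=-\int_Xh_{2t}\,\Delta h$. Then $e(0)\ge1-C\delta$. Since $h$ is $1$-Lipschitz, \eqref{eq:heat} gives $|h_2-h|\le C$, and so
\[ e(0)-e(1)=\int_X(h_2-h)\,\Delta h\le C\delta . \]
Also, $-e'(t)=2\int_X(\Delta h_t)^2$ is nonincreasing, so $\int_X(\Delta h_1)^2\le C\delta$. Take $v=\nabla h_1$. Bochner's formula gives both $|v|\le1$ and $\int_X|\nabla v|^2=\int_X(\Delta h_1)^2$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:low}
For all $\lambda\ge1$,
\[ \int_{\{F\le\lambda\}}\det Q\le C\lambda^nD^{-1/4}. \]
\end{proposition}
\begin{proof}
By Corollary \ref{cor:radius}, we have $\rho\ge2a$ on $\{F\le\lambda\}$, where $a=c\lambda^{-1/4}$. Let $\chi=\min\{1,\max\{0,\rho/a-1\}\}$. Then $\chi=1$ on $\{F\le\lambda\}$, $|\nabla\chi|\le1/a$, and $|R|\le a^{-2}$ on the support of $\chi$.

Let $v$ be as in Lemma \ref{lem:field}. By the Ricci identity, $Q(v,v)$ equals $2R_{ijkl}v_l\nabla_i\nabla_jv_k$ up to a universal sign. Integrating by parts and using $\nabla_iR_{ijkl}=0$, we get
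\[ \int_X\chi\,Q(v,v)\le C\int_X|R|\,|\nabla(\chi v)|\,|\nabla v|\le Ca^{-2}\big(a^{-1}D^{-1/4}+D^{-1/2}\big)\le C\lambda D^{-1/4}. \]
The smallest eigenvalue of $Q$ is at most $Q(v,v)+f\cdot(1-|v|^2)$, and all its eigenvalues are at most $f$. On $\{F\le\lambda\}$ this gives
\[ \det Q\le\lambda^{n-1}Q(v,v)+\lambda^n\big(1-|v|^2\big). \]
It remains to integrate.
\end{proof}

\begin{proof}[Proof of Main Theorem]
By Corollary \ref{cor:radius}, the weak $L^1$ inequality and \eqref{eq:hs},
\[ \vol\{\rho<r\}\le\vol\{F>cr^{-4}\}\le Cr^4\int_Xf\le Cr^4 . \]
This is (1).

Now let $n\ge2$. By \eqref{eq:hs} and H\"older's inequality, $\cE\ge c$. Proposition \ref{prop:high} and Corollary \ref{cor:mass} therefore provide $\lambda$ with $1\le\lambda\le e^{C\cE}$ such that $\{F>\lambda\}$ carries at most half of $\int_X\det Q$. By Proposition \ref{prop:low},
\[ c\le\int_{\{F\le\lambda\}}\det Q\le C\lambda^nD^{-1/4}. \]
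Hence $D\le C\lambda^{4n}\le e^{C\cE}$.

To bound the curvature, fix $x\in X$ and put $s=\rho(x)$. We have $\rho\le s+d(x,\cdot)$, and $V(x,r)\ge(r/D)^{4n}$ for $r\le D$. If $s<D$, then Corollary \ref{cor:radius} and the strong $L^n$ inequality give
\[ C\cE\ge\int_X\rho^{-4n}\ge\int_X\big(s+d(x,\cdot)\big)^{-4n}=4n\int_0^\infty\frac{V(x,r)\,dr}{(s+r)^{4n+1}}\ge cD^{-4n}\log\frac Ds . \]
So in all cases $s\ge D\exp(-C\cE D^{4n})$, and $|R|(x)\le s^{-2}\le\exp(e^{C\cE})$.

Finally, $\cE$ is unchanged by rescaling, so the normalization of the volume is no restriction. If $\cE\le E$, we have bounded the diameter and the curvature at volume $1$. Cheeger's theorem \cite{che70} leaves finitely many diffeomorphism types. By Huybrechts \cite{huy03}, each of them carries finitely many deformation types of compact hyper-K\"ahler structures.
\end{proof}

\section{Monotonicity of the curvature energy}\label{sec:mono}
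It remains to prove Theorem \ref{thm:mono}. Let $X$ be a complete hyper-K\"ahler manifold. Fix $x\in X$, and write $H_t=H_t(x,\cdot)$ and $d=d(x,\cdot)$. The first step is a quaternionic form of the matrix Harnack inequalities of \cite{ham93a,cn05}. Unlike those, it needs no hypothesis on the sign of the curvature.

\begin{lemma}\label{lem:harnack}
For all $t>0$, we have $\overline{\nabla^2\log H_t}\ge-\frac1{2t}\,g$.
\end{lemma}
\begin{proof}
Fix $\tau,T>0$. For $0\le t\le T$, let $\ell=\log H_{t+\tau}$ and $N=\nabla^2\ell$, so that $\partial_t\ell=\Delta\ell+|\nabla\ell|^2$. On a Ricci-flat manifold, commuting derivatives gives
\[ \nabla^2\Delta\ell=\Delta N+2\mathring RN,\qquad\nabla^2|\nabla\ell|^2=2N^2+2\nabla_{\nabla\ell}N+2\mathring R(d\ell\otimes d\ell). \]
By Lemma \ref{lem:identities}(1), the projection $A\mapsto\overline A$ kills both curvature terms. With $\square=\partial_t-\Delta-2\nabla_{\nabla\ell}$, we are left with $\square\overline N=2\overline{N^2}$. For a unit vector $v$, the Cauchy--Schwarz inequality then yields
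\begin{equation}\label{eq:evolution}
(\square\overline N)(v,v)=\frac12\sum_L|NLv|^2\ge\frac12\sum_LN(Lv,Lv)^2\ge2\overline N(v,v)^2 .
\end{equation}

We apply the maximum principle with a cutoff function $\varphi$; if $X$ is compact, one can take $\varphi=1$. Let $\zeta$ be a smooth nonincreasing function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $b\ge1$, put $\varphi=\zeta\big(b^{-1}\log(1+d^2)\big)^2$. By \eqref{eq:heat}, $|\nabla\ell|$ is at most a multiple of $1+d$. Together with Laplacian comparison, this gives
\[ -\Delta\varphi-2\langle\nabla\ell,\nabla\varphi\rangle+2\frac{|\nabla\varphi|^2}\varphi\le\frac{C_\tau}b \]
where $\varphi>0$, with $C_\tau$ depending only on $n$ and $\tau$. At the cut locus we replace $d$ by an upper barrier, following Calabi's usual argument.

Consider the minimum of $t\varphi\overline N(v,v)$ over all unit tangent vectors $v$ and $0\le t\le T$. Suppose that it equals $-a<0$. It is then attained at a point where $t\varphi>0$. Extend the minimizing vector by parallel transport along radial geodesics, and set $w=\overline N(v,v)$. At the minimum we have $w<0$ and $\nabla(\varphi w)=0$, and $\square w\ge2w^2$ by \eqref{eq:evolution}. Thus
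\[ 0\ge\square(t\varphi w)\ge\varphi w+2t\varphi w^2+tw\,\frac{C_\tau}b . \]
Multiplying by $t\varphi$ gives $0\ge-a+2a^2-aTC_\tau/b$, that is, $2a\le1+TC_\tau/b$. Letting $b\to\infty$, we obtain $t\overline N\ge-\frac12g$. Now let $\tau\to0$.
\end{proof}

The second step is to pair this inequality with the tensor $Q$.

\begin{proof}[Proof of Theorem \ref{thm:mono}]
We have $\nabla^2H_t\ge H_t\nabla^2\log H_t$. Since $Q\ge0$ and $Q=\overline Q$, Lemma \ref{lem:harnack} gives
\[ \langle Q,\nabla^2H_t\rangle\ge H_t\big\langle Q,\overline{\nabla^2\log H_t}\big\rangle\ge-\frac1{2t}fH_t . \]
Let $\chi\ge0$ be a Lipschitz function with compact support, and put $\phi(t)=\int_X\chi fH_t$. By Lemma \ref{lem:identities}(2), the tensor $S=fg-4Q$ is divergence free. Testing this against the vector field $\chi\nabla H_t$, we get
\begin{equation}\label{eq:phi}
\begin{aligned}
\phi'(t)=\int_X\chi f\Delta H_t&=4\int_X\chi\langle Q,\nabla^2H_t\rangle-\int_XS(\nabla\chi,\nabla H_t)\\
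&\ge-\frac2t\,\phi(t)-C\int_Xf\,|\nabla\chi|\,|\nabla H_t| .
\end{aligned}
\end{equation}
If $X$ is compact, the choice $\chi=1$ proves the second item.

For the first item, we may assume $s\le r/2$ by volume comparison. Take $0\le\chi\le1$ equal to $1$ on $B(x,r/2)$ and to $0$ outside $B(x,r)$, with $|\nabla\chi|\le2/r$. For $d\ge r/2$ and $t\le r^2$, \eqref{eq:heat} and Bishop--Gromov give
\[ |\nabla H_t|\le\frac{C\,e^{-r^2/24t}}{\sqrt t\,V(x,\sqrt t)}\le\frac C{r\,V(x,r)} . \]
So \eqref{eq:phi} implies $(t^2\phi)'\ge-Cr^{-2}\Theta(x,r)$ for $t\le r^2$. Integrating from $s^2$ to $r^2$,
\[ s^4\phi(s^2)\le r^4\phi(r^2)+C\,\Theta(x,r). \]
By \eqref{eq:heat} once more, $s^4\phi(s^2)\ge c\,\Theta(x,s)$ and $r^4\phi(r^2)\le C\,\Theta(x,r)$. Hence $\Theta(x,s)\le C\,\Theta(x,r)$.
\end{proof}

\begin{thebibliography}{EFGMS25}

\bibitem[AC91]{ac91} M. Anderson and J. Cheeger, \emph{Diffeomorphism finiteness for manifolds with Ricci curvature and $L^{n/2}$-norm of curvature bounded}, Geom. Funct. Anal. \textbf{1} (1991).

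\bibitem[And92]{and92} M. Anderson, \emph{The $L^2$ structure of moduli spaces of Einstein metrics on $4$-manifolds}, Geom. Funct. Anal. \textbf{2} (1992).

\bibitem[AV06]{av06} S. Alesker and M. Verbitsky, \emph{Plurisubharmonic functions on hypercomplex manifolds and HKT-geometry}, J. Geom. Anal. \textbf{16} (2006).

\bibitem[CFG92]{cfg92} J. Cheeger, K. Fukaya, and M. Gromov, \emph{Nilpotent structures and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. \textbf{5} (1992).

\bibitem[Che70]{che70} J. Cheeger, \emph{Finiteness theorems for Riemannian manifolds}, Amer. J. Math. \textbf{92} (1970).

\bibitem[CN05]{cn05} H.-D. Cao and L. Ni, \emph{Matrix Li--Yau--Hamilton estimates for the heat equation on K\"ahler manifolds}, Math. Ann. \textbf{331} (2005).

\bibitem[CN15]{cn15} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension $4$ conjecture}, Ann. of Math. \textbf{182} (2015).

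\bibitem[CT05]{ct05} J. Cheeger and G. Tian, \emph{Anti-self-duality of curvature and degeneration of metrics with special holonomy}, Comm. Math. Phys. \textbf{255} (2005).

\bibitem[CT06]{ct06} J. Cheeger and G. Tian, \emph{Curvature and injectivity radius estimates for Einstein $4$-manifolds}, J. Amer. Math. Soc. \textbf{19} (2006).

\bibitem[EFGMS25]{efgms} P. Engel, S. Filipazzi, F. Greer, M. Mauri, and R. Svaldi, \emph{Boundedness of some fibered K-trivial varieties}, preprint, 2025.

\bibitem[EMar26]{emar} P. Engel and L. Marquand, \emph{Classification of hyperk\"ahler manifolds}, in Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

\bibitem[EMau26]{em26} P. Engel and M. Mauri, \emph{Hyperk\"ahler SYZ conjecture}, arXiv:2610.12277.

\bibitem[FWZ26a]{fwz1} J. Fu, S. Wang, and Z. Zheng, \emph{A linear bound for the second Betti number of hyperk\"ahler manifolds}, arXiv:2611.39840.

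\bibitem[FWZ26b]{fwz2} J. Fu, S. Wang, and Z. Zheng, \emph{The second Betti number of hyperk\"ahler manifolds in high dimensions}, arXiv:2612.20935.

\bibitem[GTZ13]{gtz13} M. Gross, V. Tosatti, and Y. Zhang, \emph{Collapsing of abelian fibered Calabi--Yau manifolds}, Duke Math. J. \textbf{162} (2013).

\bibitem[Ham93a]{ham93a} R. Hamilton, \emph{A matrix Harnack estimate for the heat equation}, Comm. Anal. Geom. \textbf{1} (1993).

\bibitem[Ham93b]{ham93b} R. Hamilton, \emph{Monotonicity formulas for parabolic flows on manifolds}, Comm. Anal. Geom. \textbf{1} (1993).

\bibitem[HS01]{hs01} N. Hitchin and J. Sawon, \emph{Curvature and characteristic numbers of hyper-K\"ahler manifolds}, Duke Math. J. \textbf{106} (2001).

\bibitem[Huy03]{huy03} D. Huybrechts, \emph{Finiteness results for compact hyperk\"ahler manifolds}, J. Reine Angew. Math. \textbf{558} (2003).

\bibitem[Jia23]{jia23} C. Jiang, \emph{Positivity of Riemann--Roch polynomials and Todd classes of hyperk\"ahler manifolds}, J. Algebraic Geom. \textbf{32} (2023).

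\bibitem[JN21]{jn21} W. Jiang and A. Naber, \emph{$L^2$ curvature bounds on manifolds with bounded Ricci curvature}, Ann. of Math. \textbf{193} (2021).

\bibitem[KL20]{kl20} Y.-J. Kim and R. Laza, \emph{A conjectural bound on the second Betti number for hyper-K\"ahler manifolds}, Bull. Soc. Math. France \textbf{148} (2020).

\bibitem[KLZ08]{klz08} S. Kong, P. Li, and D. Zhou, \emph{Spectrum of the Laplacian on quaternionic K\"ahler manifolds}, J. Differential Geom. \textbf{78} (2008).

\bibitem[Kot07]{kot07} B. Kotschwar, \emph{Hamilton's gradient estimate for the heat kernel on complete manifolds}, Proc. Amer. Math. Soc. \textbf{135} (2007).

\bibitem[Li22]{li22} Y. Li, \emph{Strominger--Yau--Zaslow conjecture for Calabi--Yau hypersurfaces in the Fermat family}, Acta Math. \textbf{229} (2022).

\bibitem[LY86]{ly86} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. \textbf{156} (1986).

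\bibitem[M\"ul90]{mul90} S. M\"uller, \emph{Higher integrability of determinants and weak convergence in $L^1$}, J. Reine Angew. Math. \textbf{412} (1990).

\bibitem[Ni04]{ni04} L. Ni, \emph{A monotonicity formula on complete K\"ahler manifolds with nonnegative bisectional curvature}, J. Amer. Math. Soc. \textbf{17} (2004).

\bibitem[Ope26]{oai26} OpenAI, \emph{The strong hyperk\"ahler SYZ conjecture}, preprint, 2026.

\bibitem[SC92]{sc92} L. Saloff-Coste, \emph{Uniformly elliptic operators on Riemannian manifolds}, J. Differential Geom. \textbf{36} (1992).

\end{thebibliography}
\end{document}
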